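\documentclass[letterpaper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\np}[1]{\langle #1\rangle}

\begin{document}

\title[Equality in the Khovanskii--Teissier inequality]{Equality in the mixed Khovanskii--Teissier inequality for non-pluripolar masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the equality cases of the mixed Khovanskii--Teissier inequality for non-pluripolar masses of closed positive $(1,1)$-currents on a compact K\"ahler manifold. The $n-2$ reference currents must have positive mass, and nothing else is assumed about the singularities of any of the currents. Up to scaling and up to currents carried by pluripolar sets, every equality case comes from an equality case of Witt Nystr\"om's monotonicity theorem.
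\end{abstract}

\maketitle

\section{Introduction}

In this paper $(X,\omega)$ is a connected compact K\"ahler manifold of dimension $n\geq 2$, and \emph{current} means closed positive $(1,1)$-current. Any $n$ currents have a non-pluripolar product $\np{T_1\wedge\dots\wedge T_n}$, which is a finite positive measure \cite{BEGZ}. Its total mass depends on the singularities of the currents as well as on their classes. By the monotonicity theorem of Witt Nystr\"om \cite{WN}, extended to mixed products by Darvas--Di Nezza--Lu \cite{DDL18}, making a current more singular cannot increase this mass.

Fix currents $T_1,\dots,T_{n-2}$ and put
\[
(A,B):=\int_X\np{A\wedge B\wedge T_1\wedge\dots\wedge T_{n-2}}.
\]
For K\"ahler forms, the Khovanskii--Teissier inequality says that
\begin{equation}\label{KT}
(A,B)^2\geq (A,A)(B,B),
\end{equation}
with equality only if the classes of $A$ and $B$ are proportional. Singular currents have many more equality cases. For torus-invariant currents on $\mathbb P^n$, \eqref{KT} is the Alexandrov--Fenchel inequality for convex bodies. The problem of describing its extremals goes back to Minkowski and Alexandrov; see \cite{Sch,SvH23}.

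Monotonicity supplies equality cases. If $M$ is less singular than both $A$ and $B$ and $(M,M)=(A,A)=(B,B)$, then $(A,B)\leq(M,M)$, which is the reverse of \eqref{KT}. We may also add currents that non-pluripolar products do not see.

\begin{definition}
A current $R$ is \emph{polar} if its non-pluripolar part $\np{R}$ is zero. A current $M$ \emph{dominates} a current $A$ if, for some polar current $R$, it is cohomologous to $\np{A}+R$ and less singular than $\np{A}+R$.
\end{definition}

This corresponds to one convex body containing a translate of another. We say that $T$ has \emph{positive mass} if $\int_X\np{T^n}>0$. Our main result is that there are no other equality cases.

\begin{theorem}\label{main}
Let $T_1,\dots,T_{n-2}$ be currents of positive mass. Then \eqref{KT} holds for all currents $A$ and $B$. If $(A,B)>0$, the following are equivalent.
\begin{enumerate}
\item[(i)] Equality holds in \eqref{KT}.
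\item[(ii)] There are $c>0$ and a current $M$ dominating $A$ and $cB$ with
$$(M,M)=(A,A)=(cB,cB).$$
\item[(iii)] There are $c>0$ and a current $M$ dominating $A$ and $cB$ with
$$(M,D)=(A,D)=(cB,D)\quad\text{for every current }D.$$
\end{enumerate}
\end{theorem}

\begin{remark}
The currents may have dense pole sets, and their masses need not be determined by Lelong numbers on the blow-ups of $X$. We do not treat reference currents of zero mass. In that case further extremals appear already for polytopes \cite{SvH23}.
\end{remark}

The equality cases of the mixed Brunn--Minkowski inequalities follow.

\begin{corollary}\label{BM}
Let $2\leq p\leq n$, let $A,B,T_1,\dots,T_{n-p}$ have positive mass, and write $m(D):=\int_X\np{D^p\wedge T_1\wedge\dots\wedge T_{n-p}}$. Then
$$m(A+B)^{1/p}\geq m(A)^{1/p}+m(B)^{1/p}.$$
Equality holds if and only if there are $c>0$ and a current $M$ dominating $A$ and $cB$ with $m(M)=m(A)=m(cB)$.
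\end{corollary}

In the toric case the theorem takes the following form, where $V$ denotes mixed volume.

\begin{corollary}\label{convex}
Let $\mathcal K=(K_1,\dots,K_{n-2})$ be convex bodies in $\mathbb R^n$ with non-empty interior, and let $K,L$ be convex bodies with $V(K,L,\mathcal K)>0$. Then $V(K,L,\mathcal K)^2=V(K,K,\mathcal K)V(L,L,\mathcal K)$ if and only if there is $L'=cL+a$, with $c>0$ and $a\in\mathbb R^n$, such that the convex hull $K'$ of $K\cup L'$ satisfies
$$V(K',K',\mathcal K)=V(K,K,\mathcal K)=V(L',L',\mathcal K).$$
\end{corollary}

The proof of Theorem \ref{main} starts from a current $W$ that behaves like a complete K\"ahler metric of finite volume on the complement of all the poles. Without changing their singularity types, we make the reference currents comparable to $W$ wherever the potential of $W$ is bounded. After regularizing, we solve a linear elliptic equation. In the equality case, with $B$ suitably scaled, this gives functions $u_j$ with $dd^cu_j$ close to $B-A$ away from the poles. The main estimate (Lemma \ref{mass}) bounds the mass of a smoothed version of $A+dd^c\max(u_j,0)$ uniformly up to the poles. It implies that the $u_j$ converge to a difference of quasi-psh functions on all of $X$, and $M$ is built from this limit.

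\subsection{Related work}

Darvas--Di Nezza--Lu \cite{DDL21} proved that the non-pluripolar Monge--Amp\`ere mass is log-concave. For two nef and big classes, equality in the Brunn--Minkowski inequality was characterized by Boucksom--Favre--Jonsson \cite{BFJ} and, in the K\"ahler case, by Fu--Xiao \cite{FX}. Those results concern equality in the whole chain of Khovanskii--Teissier inequalities between two classes, which forces proportionality.

Schneider \cite{Sch} conjectured a description of the extremals of the Alexandrov--Fenchel inequality. Shenfeld--van Handel found the extremals of Minkowski's quadratic inequality \cite{SvH22}, and those of the Alexandrov--Fenchel inequality when the reference bodies are polytopes \cite{SvH23}. Hu--Xiao \cite{HX} studied the analogous problem for nef classes, where the answer is phrased in terms of prime divisors. Dang--Favre \cite{DF} developed the intersection theory of nef b-divisors, and Xia \cite{Xia1,Xia2} relates b-divisors to currents. They compute non-pluripolar masses only for so-called $\mathcal I$-good singularities. We claim no priority for the inequality \eqref{KT} itself, nor for the toric or $\mathcal I$-good cases of Theorem \ref{main}. The contribution here is the equality case with arbitrary singularities in all $n$ entries.

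Deducing \eqref{KT} from a linear equation and the pointwise Hodge--Riemann relation is the classical argument, which Gromov \cite{Gro} applied to convex bodies. Lemma \ref{poincare} is in the spirit of Vigny's work \cite{Vig} on the complex Sobolev space of Dinh--Sibony.

\section{Preliminaries}\label{prel}

We normalize $dd^c$ so that $dd^c\log|z|^2=\delta_0$ on $\mathbb C$. A current $\theta+dd^c\varphi$ is \emph{less singular} than $\theta+dd^c\psi$ if $\varphi\geq\psi-O(1)$.

Fix a smooth non-decreasing function $\chi$ with $\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$. Fix also a smooth convex function $h$ with $h(y)=\max(y,0)$ for $|y|\geq1$. Then $0\leq h'\leq 1$ and $h(y)\geq\max(y,0)$. The expression $a+h(b-a)$ is a regularized maximum: it is increasing in $a$ and $b$, and it is $\theta$-psh if $a$ and $b$ are.

Non-pluripolar products are closed, symmetric, multilinear and local in the plurifine topology, and they do not charge pluripolar sets \cite[\S1]{BEGZ}. In particular $(\cdot,\cdot)$ extends to a symmetric bilinear form on the vector space of differences of currents.

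\begin{theorem}[\cite{WN}, {\cite[Thm.~1.1]{DDL18}}]\label{mono}
If $D_i$ is cohomologous to $D_i'$ and less singular than $D_i'$ for $i=1,\dots,n$, then $\int_X\np{D_1\wedge\dots\wedge D_n}\geq\int_X\np{D_1'\wedge\dots\wedge D_n'}$.
\end{theorem}

By Bedford--Taylor \cite{BT}, $u_0\,dd^cu_1\wedge\dots\wedge dd^cu_p$ is weakly continuous along uniformly bounded decreasing sequences of psh functions. On $(-\infty,0]$ the function $\chi$ is a difference of two smooth convex non-decreasing functions that are constant near $-\infty$. We may therefore use a cutoff $\chi(\eta/s)$, with $\eta\leq0$ quasi-psh, in place of $u_0$. This has two consequences.

First, a non-pluripolar product with a polar factor $R$ vanishes. Indeed, write $R=dd^cr$ locally, with $r\leq0$. Then $\chi(r/s)\,dd^c\max(r,-3s)=0$. The wedge product of this with $dd^c$ of smooth psh functions is zero, and by regularization the same holds for bounded psh functions. Now let $s\to\infty$. Since $A-\np A$ is polar, Theorem \ref{mono} gives
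\begin{equation}\label{dom}
\int_X\np{M\wedge D_2\wedge\dots\wedge D_n}\geq\int_X\np{A\wedge D_2\wedge\dots\wedge D_n}\quad\text{if $M$ dominates $A$.}
\end{equation}

The second consequence is a convergence statement.

\begin{lemma}\label{conv}
Let $\eta_k\leq-1$ and $\varphi^1_k,\dots,\varphi^p_k\geq C\eta_k$ be $C\omega$-psh functions decreasing to quasi-psh functions $\eta,\varphi^1,\dots,\varphi^p$. Let $\theta^i_k\to\theta^i$ uniformly be smooth closed forms with $\theta^i+dd^c\varphi^i\geq0$. Then for each $s\geq1$,
\[
\chi(\eta_k/s)\bigwedge_i(\theta^i_k+dd^c\varphi^i_k)\longrightarrow\chi(\eta/s)\Big\langle\bigwedge_i(\theta^i+dd^c\varphi^i)\Big\rangle\quad\text{weakly.}
\]
\end{lemma}

\begin{proof}
By plurifine locality we may replace each potential $\varphi_k^i$, $\varphi^i$ by its maximum with $-2Cs-1$. The Bedford--Taylor theorem then applies.
\end{proof}

We use three further known results.

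\begin{theorem}[{\cite[Prop.~3.6]{DX}}]\label{kahler}
If $T$ has positive mass, then it is less singular than some cohomologous current $H$ with $H\geq\delta\omega$, $\delta>0$.
\end{theorem}

Together with Theorem \ref{mono}, this shows that mixed masses of currents of positive mass are positive.

\begin{theorem}[\cite{Dem}; see also {\cite[\S1]{BGL}}]\label{reg}
If $\theta+dd^c\varphi\geq\delta\omega$ with $\delta\geq0$, then $\varphi$ is the decreasing limit of functions $\varphi_k$ with analytic singularities such that $\theta+\epsilon_k\omega+dd^c\varphi_k\geq\delta\omega$, where $\epsilon_k\downarrow0$. In particular $e^{\varphi_k}$ is continuous, and $\varphi_k$ is smooth where it is finite.
\end{theorem}

\begin{theorem}[Alexandrov's inequality; see \cite{Gro,Tim}]\label{HR}
Let $\omega_0,\dots,\omega_{n-2}$ be positive definite $(1,1)$-forms on $\mathbb C^n$, and let $S=\omega_1\wedge\dots\wedge\omega_{n-2}$. If $e\neq0$ is a real $(1,1)$-form with $e\wedge\omega_0\wedge S=0$, then $e^2\wedge S<0$.
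\end{theorem}

The words \emph{in measure}, \emph{almost everywhere} and \emph{median} refer to $\omega^n$. We use the Poincar\'e inequality in the form
\begin{equation}\label{P}
\int_XU^2\omega^n\leq C\int_XdU\wedge d^cU\wedge\omega^{n-1}\quad\text{if $0$ is a median of }U.
\end{equation}
The last lemma of this section passes from $\omega^n$ to Monge--Amp\`ere measures.

\begin{lemma}\label{poincare}
Let $V_j=\Lambda\omega+dd^cr_j\geq\omega$ and $V_j'=\Lambda'\omega+dd^cr_j'\geq0$, where $(r_j)$ and $(r_j')$ are uniformly bounded decreasing sequences of smooth functions on $X$. Let $f_j$ be uniformly bounded smooth functions tending to $0$ in measure, with $\sup_j\int_Xdf_j\wedge d^cf_j\wedge V_j^{n-1}<\infty$. Then
$$\int_Xf_j^2\,V_j'\wedge V_j^{n-1}\to0.$$
\end{lemma}

\begin{proof}
Let $0\leq p\leq n-1$ and $\Xi_j:=V_j^p\wedge\omega^{n-1-p}$. We show that $\int f_j^2\,\omega\wedge\Xi_j\to0$ implies $\int f_j^2\,V_j'\wedge\Xi_j\to0$. The lemma follows by induction on $p$, taking $V'=V$ at every step but the last.

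For $j\geq l$, Stokes' theorem gives
\[
\int f_j^2\,V_j'\wedge\Xi_j=\int f_j^2\,V_l'\wedge\Xi_j-2\int f_j\,df_j\wedge d^c(r_j'-r_l')\wedge\Xi_j .
\]
For fixed $l$ the first term tends to $0$. Since $\Xi_j\leq V_j^{n-1}$, the Cauchy--Schwarz inequality bounds the square of the second term by a uniform constant times
\[
\int d(r_l'-r_j')\wedge d^c(r_l'-r_j')\wedge\Xi_j\leq\int(r_l'-r_j')\,V_j'\wedge\Xi_j .
\]
By Bedford--Taylor, the right side tends to $\int(r_l'-r_\infty')V_\infty'\wedge\Xi_\infty$ as $j\to\infty$. This tends to $0$ as $l\to\infty$ by monotone convergence.
\end{proof}

\section{A complete metric adapted to the poles}\label{constr}

Assume that $T_1,\dots,T_{n-2}$ have positive mass, and choose $H_l\geq\delta\omega$ more singular than $T_l$ by Theorem \ref{kahler}. Let $D_1,\dots,D_N$ be any non-empty finite list of currents containing all the $T_l$ and $H_l$. Write $D_i=\theta_i+dd^c\varphi_i$ with $\varphi_i\leq-2$. For $T_l$ and $H_l$ we use the same smooth form $\vartheta_l$, and call the potentials $\tau_l$ and $\kappa_l$.

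For $y\leq-1$ let $g(y):=y-\sqrt{-y}$, so that $1\leq g'\leq3/2$ and $g''(y)=|y|^{-3/2}/4$. With a large constant $\Lambda$ and $\sigma:=\delta/\Lambda\leq 1$, define
\begin{align*}
\rho&:=\textstyle\sum_ig(\varphi_i),& W&:=\Lambda\omega+dd^c\rho,\\
\psi_l&:=\kappa_l+\sigma\rho,& G_l&:=\vartheta_l+dd^c\psi_l=H_l-\delta\omega+\sigma W,\\
\hat\tau_l&:=\log(e^{\tau_l}+e^{\kappa_l}+e^{\psi_l}),& \hat T_l&:=\vartheta_l+dd^c\hat\tau_l .
\end{align*}
For $\Lambda$ large we have $W\geq\omega+\sum_iD_i$. The difference $\hat\tau_l-\tau_l$ is bounded, so by Theorem \ref{mono} we may compute $(\cdot,\cdot)$ with the $\hat T_l$ in place of the $T_l$. We write $S:=\hat T_1\wedge\dots\wedge\hat T_{n-2}$.

Theorem \ref{main} will be deduced from the next proposition.

\begin{proposition}\label{key}
Let $A$ and $B$ be linear combinations of $D_1,\dots,D_N,W$ with non-negative coefficients, and suppose that $(A,W)=(B,W)$. Then $(A-B,A-B)\leq0$.

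If $(A-B,A-B)=0$, then there are polar currents $R,R'$ and a function $u\in L^1(X)$ such that
$$dd^cu=(\np B+R')-(\np A+R),$$
and the current $M:=\np A+R+dd^ch(u)$ satisfies $(M,W)\leq(A,W)$. Moreover $dd^cu=B-A$ on every open set where $\rho$ is locally bounded.
\end{proposition}

The potential of $M$ is a regularized maximum of potentials of $\np A+R$ and $\np B+R'$. Hence $M$ is positive and dominates both $A$ and $B$.

We first regularize. Take $\varphi_{i,k}\downarrow\varphi_i$ from Theorem \ref{reg}, keeping the lower bound $\delta\omega$ for the $H_l$. We may assume that $\varphi_{i,k}\leq-1$. Repeat the definitions above with $\varphi_{i,k}$ and $\theta_i+\epsilon_k\omega$ in place of $\varphi_i$ and $\theta_i$. All the resulting potentials decrease to the original ones, and they are smooth on the open set $\{\rho_k>-\infty\}$. We may take $\Lambda$ independent of $k$ and so large that on this set
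\begin{equation}\label{W}
W_k\geq\omega+\sum_iD_{i,k}+\tfrac14\sum_i|\varphi_{i,k}|^{-3/2}\,d\varphi_{i,k}\wedge d^c\varphi_{i,k}.
\end{equation}

Below, constants $C$ do not depend on $k$ or $s$, and constants $C_s$ do not depend on $k$. Norms $|\cdot|$ of forms are taken with respect to $W_k$. A fixed smooth form on $X$ has bounded norm, because $W_k\geq\omega$. We also have $0\leq A_k,B_k\leq CW_k$.

Since $\rho_k\leq\varphi_{i,k}$, \eqref{W} gives $|d\varphi_{i,k}|^2+|d\rho_k|^2\leq C|\rho_k|^{3/2}$, and clearly $|dd^c\rho_k|\leq C$. The cutoffs $\chi_s:=\chi(\rho_k/s)$, $s\geq1$, therefore satisfy
\begin{equation}\label{cut}
|d\chi_s|^2+|dd^c\chi_s|\leq Cs^{-1/2}.
\end{equation}

Put $y_{l,k}:=\psi_{l,k}-\hat\tau_{l,k}$. The definitions give
\begin{equation}\label{y}
3\rho_k\leq y_{l,k}\leq\sigma\rho_k,\qquad\sigma W_k\leq G_{l,k}\leq2W_k .
\end{equation}
The form $\hat T_{l,k}$ is a convex combination of $T_{l,k}$, $H_{l,k}$ and $G_{l,k}$, in which $G_{l,k}$ has weight $e^{y_{l,k}}$, plus a semipositive term quadratic in the gradients of their potentials. Hence
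\begin{equation}\label{comp}
C_s^{-1}W_k\leq\hat T_{l,k}\leq C_sW_k,\qquad|dy_{l,k}|\leq C_s\qquad\text{on }\{\rho_k\geq-s\}.
\end{equation}

Let $t_j:=j^4$. By Lemma \ref{conv} there is an increasing sequence $k_j$ with the following property. For $t\in\{t_j,3t_j\}$ and every product $Z$ of $n$ of the currents $D_i,W,\hat T_l$, the integral $\int\chi(\rho_{k_j}/t)Z_{k_j}$ is within $1/j$ of $\int\chi(\rho/t)\np Z$. From now on we write the index $j$ for $k_j$. Let $\Omega_j$ be the set where $\rho_j$ exceeds a chosen regular value in $(-3t_j,-2t_j)$. Then
\begin{equation}\label{masses}
\lim_j\int\chi_{t_j}Z_j=\lim_j\int_{\Omega_j}Z_j=\int_X\np Z .
\end{equation}
In particular $W_j^n$ and $\mu_j:=W_j^2\wedge S_j$ have bounded mass on $\Omega_j$. We regard $\mu_j$ as a measure on $\Omega_j$. By \eqref{masses} and Lemma \ref{conv},
\begin{equation}\label{tight}
\lim_{s\to\infty}\limsup_j\mu_j\{\rho_j<-s\}=0 .
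\end{equation}

Lemma \ref{poincare} can be applied with $W_j$ in place of $V_j$, and of $V_j'$, to functions supported in $\{\rho_j\geq-s\}$. Indeed, the smooth function $r_j:=h(\rho_j+s+1)$ gives a form $V_j\geq\omega$ that equals $W_j$ on this set.

The proof of Proposition \ref{key} rests on three lemmas. Define $f_j$ by $(A_j-B_j)\wedge W_j\wedge S_j=f_j\mu_j$. Then $|f_j|\leq C$ and $\int f_j\mu_j\to(A-B,W)=0$. Let $v_j\in C^\infty(\overline\Omega_j)$ solve the linear elliptic problem
\begin{equation}\label{eq}
j^{-1}v_j\,\mu_j-dd^cv_j\wedge W_j\wedge S_j=f_j\mu_j,\qquad v_j|_{\partial\Omega_j}=0,
\end{equation}
and extend it by zero to $X$. Put
$$w_j:=v_j/j,\qquad e_j:=A_j-B_j+dd^cv_j,$$
so that \eqref{eq} reads $e_j\wedge W_j\wedge S_j=w_j\mu_j$.

\begin{lemma}\label{hodge}
We have $\int w_j^2\mu_j\to0$ and $(A-B,A-B)\leq0$. If $(A-B,A-B)=0$, then
\begin{equation}\label{small}
\int_{\{\rho_j\geq-s\}}|e_j|^2\,W_j^n\to0\qquad\text{for every }s.
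\end{equation}
\end{lemma}

\begin{proof}
The maximum principle gives $|w_j|\leq C$. Multiplying \eqref{eq} by $v_j$ and integrating by parts, we get
\begin{equation}\label{energy}
\int_{\Omega_j}dv_j\wedge d^cv_j\wedge W_j\wedge S_j\leq Cj,\qquad\int w_j^2\mu_j\leq\int f_jw_j\mu_j .
\end{equation}
By \eqref{comp} it follows that $\int_{\{\rho_j\geq-s\}}dw_j\wedge d^cw_j\wedge W_j^{n-1}\leq C_s/j$.

Let $c_j$ be a median of $w_j$. Applying \eqref{P} to $\chi_s(w_j-c_j)$ and using \eqref{cut}, we find
$$\limsup_j\int\chi_s^2(w_j-c_j)^2\omega^n\leq Cs^{-1/2}.$$
The set $\{\rho_j<-s\}\subset\{\rho<-s\}$ has volume $O(1/s)$, so $w_j-c_j\to0$ in measure. Lemma \ref{poincare} now gives $\int\chi_s^2(w_j-c_j)^2W_j^n\to0$. By \eqref{comp} and \eqref{tight} we get $\int(w_j-c_j)^2\mu_j\to0$. Therefore
$$\int w_j^2\mu_j\leq c_j\int f_j\mu_j+o(1)\to0 .$$

Next, Stokes' theorem gives
\begin{align*}
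\int\chi_{t_j}e_j^2\wedge S_j={}&\int\chi_{t_j}(A_j-B_j)^2\wedge S_j-2\int d\chi_{t_j}\wedge d^cv_j\wedge(A_j-B_j)\wedge S_j\\
&-\int dv_j\wedge d^cv_j\wedge dd^c\chi_{t_j}\wedge S_j .
\end{align*}
Apply the Cauchy--Schwarz inequality for the positive forms $A_j\wedge S_j$ and $B_j\wedge S_j$, together with \eqref{cut} and \eqref{energy}. Since $t_j^{-1/2}=j^{-2}$, the last two terms are $O(j^{-1/2})$ and $O(j^{-1})$.

The form $e_j^0:=e_j-w_jW_j$ satisfies $e_j^0\wedge W_j\wedge S_j=0$ and $e_j^2\wedge S_j=(e_j^0)^2\wedge S_j+w_j^2\mu_j$. By \eqref{masses} we obtain
$$(A-B,A-B)=\lim_j\int\chi_{t_j}(e_j^0)^2\wedge S_j .$$
The integrand is non-positive by Theorem \ref{HR}. On $\{\rho_j\geq-s\}$, in a $W_j$-unitary frame, the $\hat T_{l,j}$ stay in a fixed compact set of positive definite forms by \eqref{comp}. So there the strict inequality of Theorem \ref{HR} is uniform:
$$-(e_j^0)^2\wedge S_j\geq C_s^{-1}|e_j^0|^2W_j^n .$$
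This proves the remaining assertions.
\end{proof}

For the rest of the section assume that $(A-B,A-B)=0$. Let $u_j$ be $v_j$ minus a median of $v_j$. For $c\in\mathbb R$ define semipositive forms on $\Omega_j$ by
\begin{align*}
Q_j^c&:=h''(u_j-c)\,du_j\wedge d^cu_j,\\
P_j^c&:=\big(1-h'(u_j-c)\big)A_j+h'(u_j-c)B_j+Q_j^c .
\end{align*}
The form $P_j^c$ is closed up to a small error, because
\begin{equation}\label{closed}
P_j^c+h'(u_j-c)\,e_j=A_j+dd^ch(u_j-c).
\end{equation}

\begin{lemma}\label{mass}
As $j\to\infty$ we have, uniformly in $c$ and for each fixed $s$,
\begin{align}
\int\chi_{t_j}P_j^c\wedge W_j\wedge S_j&=(A,W)+o(1),\label{m1}\\
\int_{\{\rho_j\geq-s\}}P_j^c\wedge W_j^{n-1}&\leq\sigma^{2-n}(A,W)+o(1).\label{m2}
\end{align}
\end{lemma}

The point of \eqref{m2} is that the constant does not depend on $s$, although the constant in \eqref{comp} does.

\begin{proof}
Integrate \eqref{closed} against $\chi_{t_j}W_j\wedge S_j$. The term containing $e_j$ is bounded by $\int|w_j|\mu_j$, which tends to $0$. The term containing $dd^ch$ is $O(j^{-1/2})$, by Stokes' theorem, \eqref{cut} and \eqref{energy}. This proves \eqref{m1}.

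For \eqref{m2} we replace the factors $\hat T_l$ by $G_l$ one at a time. We omit the index $j$. Let
$$\Xi:=W\wedge G_1\wedge\dots\wedge G_{l-1}\wedge\hat T_{l+1}\wedge\dots\wedge\hat T_{n-2},\qquad F(y):=h(y+3s+1).$$
By \eqref{y}, $F'(y_l)=1$ on $\{\rho\geq-s\}$, and $F(y_l)$ is supported in $\{\rho\geq-s'\}$, where $s':=(3s+2)/\sigma$. For large $j$ this is a compact subset of $\Omega$. The form \eqref{closed} is closed, so
$$\int dd^cF(y_l)\wedge P^c\wedge\Xi=-\int h'(u-c)\,dd^cF(y_l)\wedge e\wedge\Xi .$$
On $\{\rho\geq-s'\}$ both $dd^cF(y_l)$ and $\Xi$ have norm at most $C_{s'}$. By \eqref{small}, the right side therefore tends to $0$ uniformly in $c$. Since $dd^cF(y_l)\geq F'(y_l)(G_l-\hat T_l)$, we get
$$\int_{\{\rho\geq-s\}}G_l\wedge P^c\wedge\Xi\leq\int_{\{\rho\geq-s'\}}\hat T_l\wedge P^c\wedge\Xi+o(1).$$
Apply this for $l=n-2,\dots,1$, and then use \eqref{m1} and $G_l\geq\sigma W$.
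\end{proof}

For $c\geq2$ consider the truncation $\gamma_c(y):=h(y+c)-h(y-c)-c$. It equals $y$ for $|y|\leq c-1$, and $\pm c$ for $\pm y\geq c+1$. By \eqref{closed},
\begin{equation}\label{trunc}
dd^c\gamma_c(u_j)=P_j^{-c}-P_j^c+\gamma_c'(u_j)\,e_j .
\end{equation}
Also $\gamma_c'(y)^2\leq\gamma_c'(y)=\int_{-c}^ch''(y-a)\,da$. Hence \eqref{m2} gives, for each $s$, for all large $j$ and all $c$,
\begin{equation}\label{grad}
\int_{\{\rho_j\geq-s\}}d\gamma_c(u_j)\wedge d^c\gamma_c(u_j)\wedge W_j^{n-1}\leq Cc .
\end{equation}

\begin{lemma}\label{limit}
Along a subsequence, $u_j$ converges almost everywhere to a function $u\in L^1(X)$ with $dd^cu=E'-E$, where $E$ and $E'$ are currents. Moreover the numbers
$$\varepsilon(c):=\limsup_j\mu_j\{|u_j|>c-1\}$$
tend to $0$ as $c\to\infty$, and
\begin{equation}\label{approx}
\limsup_j\int_{\{\rho_j\geq-s\}}\big|dd^c\gamma_c(u_j)-(B_j-A_j)\big|\,W_j^n\leq C_s\,\varepsilon(c).
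\end{equation}
\end{lemma}

\begin{proof}
Let $s_j\to\infty$ so slowly that $s_j\leq t_j$ and that \eqref{small}, \eqref{m2} and \eqref{grad} remain valid with $s=2s_j$. For fixed $c$, the smooth functions $U_{j,c}:=\chi_{s_j}\gamma_c(u_j)$ have $0$ as a median, and Dirichlet energy at most $Cc+o(1)$. Apply Rellich's theorem for all integers $c\geq 2$ and take a diagonal subsequence. Then $u_j$ converges almost everywhere to some $u:X\to[-\infty,\infty]$. By \eqref{P} we have $\int\gamma_c(u)^2\omega^n\leq Cc$. So $\{|u|\geq c+1\}$ has volume $O(1/c)$, and $u$ is finite almost everywhere.

By \eqref{m2} we may assume that, for each integer $c$, the forms $\chi_{s_j}P_j^c$ converge weakly. The limit $E_c$ is positive, with mass bounded independently of $c$. It is also closed. Indeed, by \eqref{small} it is the limit of $\chi_{s_j}(P_j^c+h'(u_j-c)e_j)$. The differential of this form is $d\chi_{s_j}\wedge(P_j^c+h'(u_j-c)e_j)$, whose $L^1(W_j^n)$-norm is $O(s_j^{-1/4})$ by \eqref{cut}, \eqref{small} and \eqref{m2}.

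Similarly, \eqref{cut} and \eqref{grad} show that $dd^cU_{j,c}-\chi_{s_j}dd^c\gamma_c(u_j)$ tends to $0$ in $L^1(W_j^n)$. So \eqref{trunc} yields
$$dd^c\gamma_c(u)=E_{-c}-E_c\quad\text{on }X.$$
Thus the Laplacians of the $\gamma_c(u)$ have uniformly bounded mass. By Green's formula, $\gamma_c(u)$ minus its mean is bounded in $L^1$. The means are bounded too, since $|\gamma_c(u)|\leq|u|<\infty$ almost everywhere. Fatou's lemma gives $u\in L^1$, and then $\gamma_c(u)\to u$ in $L^1$. We take for $E$ and $E'$ weak limits of $E_c$ and $E_{-c}$ along a sequence $c\to\infty$.

Suppose that $\varepsilon(c)\not\to0$. Then along a subsequence there are $c_j\to\infty$ such that $\mu_j\{|u_j|\geq c_j+1\}$ stays bounded away from $0$. For fixed $s$, the functions $\chi_s\gamma_{c_j}(u_j)/c_j$ are bounded by $1$ and tend to $0$ in measure. They satisfy the energy bound of Lemma \ref{poincare} by \eqref{grad}. That lemma and \eqref{comp} give $\mu_j\{|u_j|\geq c_j+1,\ \rho_j\geq-s\}\to0$, which contradicts \eqref{tight}.

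Finally, \eqref{m1}, \eqref{masses} and the definition of $P_j^c$ give, for every real $c$,
\begin{align*}
\int\chi_{t_j}Q_j^c\wedge W_j\wedge S_j&=\int\chi_{t_j}h'(u_j-c)f_j\mu_j+o(1)\\
&=-\int\chi_{t_j}\big(1-h'(u_j-c)\big)f_j\mu_j+o(1).
\end{align*}
For $c\geq2$, use the first expression for $Q_j^c$ and the second for $Q_j^{-c}$. In both cases the upper limit is at most $C\varepsilon(c)$. The forms $P_j^c-A_j-Q_j^c$ and $P_j^{-c}-B_j-Q_j^{-c}$ have bounded norm and vanish on $\{|u_j|\leq c-1\}$. Now \eqref{approx} follows from \eqref{trunc}, \eqref{small} and \eqref{comp}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
The inequality was proved in Lemma \ref{hodge}. Assume equality and let $u$ be as in Lemma \ref{limit}. A compact set on which $\rho$ is bounded lies in $\{\rho_j\geq-s\}$ for some $s$ and all $j$. So \eqref{approx} gives the last assertion of the proposition. The rest of the proof carries this argument over to plurifine open sets.

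Write $E=\theta+dd^ca$ and $E'=\theta+dd^cb$, with $a,b\leq-2$ and $u=b-a$ almost everywhere. Take $a_j\downarrow a$ and $b_j\downarrow b$ from Theorem \ref{reg}, with $a_j,b_j\leq-1$. Fix $s$ and put
$$\tilde u_j:=b_j-a_j,\qquad\eta_j:=\rho_j+a_j+b_j,\qquad\xi_j:=\chi(\eta_j/s).$$
Let $\eta$ and $\xi$ be the limits of $\eta_j$ and $\xi_j$. Let $\gamma$ be either $\gamma_c$ or $\beta_c(y):=h(y)-h(y-c)$. Note that \eqref{grad} holds for $\beta_c$ as well. Let $\Xi_j$ be either $W_j\wedge S_j$ or a fixed smooth $(n-1,n-1)$-form. We claim that
\begin{equation}\label{swap}
\int\xi_j\,dd^c\big(\gamma(u_j)-\gamma(\tilde u_j)\big)\wedge\Xi_j\to0 .
\end{equation}

Choose $F$ smooth, convex, non-decreasing and constant near $-\infty$, with $F',F''\geq1$ on $[-4s,0]$. Put
$$V_j':=\Lambda'\omega+dd^c\big(F(\eta_j)+F(a_j)+F(b_j)\big)$$
with $\Lambda'$ large. Then $V_j'\geq\omega$ on $X$. On $\{\eta_j\geq-4s\}$, a fixed multiple of $V_j'$ bounds each of the forms
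$$\pm dd^c\eta_j,\qquad d\eta_j\wedge d^c\eta_j,\qquad da_j\wedge d^ca_j,\qquad db_j\wedge d^cb_j .$$
On this set $W_j$ equals a form $V_j$ as in Lemma \ref{poincare}, and $\int_XV_j'\wedge V_j^{n-1}$ does not depend on $j$. Together with \eqref{grad}, this shows that the functions
$$q_j:=\chi(\eta_j/2s)\big(\gamma(u_j)-\gamma(\tilde u_j)\big)$$
satisfy the energy bound of that lemma. They are uniformly bounded, smooth for large $j$, and tend to $0$ almost everywhere. Hence $\int|q_j|\,V_j'\wedge V_j^{n-1}\to0$. The integral in \eqref{swap} equals $\int q_j\,dd^c(\xi_j\Xi_j)$, and $\pm dd^c(\xi_j\Xi_j)$ is bounded by a fixed multiple of $V_j'\wedge V_j^{n-1}$. This proves \eqref{swap}.

On the support of $\xi_j$ we have $|\tilde u_j|\leq2s$. So if $c\geq2s+2$, then $\gamma_c(\tilde u_j)=\tilde u_j$ and $\beta_c(\tilde u_j)=h(\tilde u_j)$ near this support.

First use \eqref{swap} with $\gamma=\gamma_c$ and a smooth test form. Apply Lemma \ref{conv} and \eqref{approx}, and let $c\to\infty$. This gives
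$$\xi\,(\np{E'}-\np E)=\xi\,(\np B-\np A).$$
As $s\to\infty$, $\xi$ increases to $1$ outside the pluripolar set $\{\eta=-\infty\}$. Hence $\np{E'}-\np E=\np B-\np A$. The polar currents $R:=E-\np E$ and $R':=E'-\np{E'}$ therefore satisfy
$$dd^cu=(\np B+R')-(\np A+R).$$

It remains to bound $(M,W)$. Let $E'':=E+dd^ch(u)$. Its potential is the decreasing limit of the functions $a_j+h(\tilde u_j)$. We have $M+E=\np A+R+E''$, and products with a polar factor vanish. By multilinearity,
$$\np{M\wedge W\wedge S}=\np{A\wedge W\wedge S}+\np{E''\wedge W\wedge S}-\np{E\wedge W\wedge S}.$$
Now use \eqref{swap} with $\gamma=\beta_c$ and $\Xi_j=W_j\wedge S_j$. Together with Lemma \ref{conv}, it gives
$$\int\xi\,\np{M\wedge W\wedge S}=\lim_j\int\xi_j\big(A_j+dd^c\beta_c(u_j)\big)\wedge W_j\wedge S_j .$$
By \eqref{closed},
\begin{align*}
A_j+dd^c\beta_c(u_j)&=P_j^0+(A_j-P_j^c)+\beta_c'(u_j)e_j\\
&\leq P_j^0+h'(u_j-c)A_j+\beta_c'(u_j)e_j .
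\end{align*}
By \eqref{m1} and Lemma \ref{hodge}, the limit is at most $(A,W)+C\varepsilon(c)$. Letting $c\to\infty$ and then $s\to\infty$, we obtain $(M,W)\leq(A,W)$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Any finite set of currents can be included in the list $D_1,\dots,D_N$. By Proposition \ref{key}, on the span of the $D_i$ and $W$, the form $(\cdot,\cdot)$ is negative semidefinite on the orthogonal complement of $W$. Hence it is not positive definite on any plane in the space of differences of currents. This implies \eqref{KT}. It also implies that
\begin{equation}\label{rad}
(D_0,D_0)>0,\quad(x,D_0)=0,\quad(x,x)\geq0\quad\Longrightarrow\quad(x,\cdot)=0,
\end{equation}
because the form is negative semidefinite on the orthogonal complement of $D_0$.

Assume (i). Then $(A,A)$ and $(B,B)$ are positive. After rescaling $B$ we may assume that $(A,A)=(A,B)=(B,B)$. By \eqref{rad} with $D_0=A$, we have $(A-B,\cdot)=0$. Include $A$ and $B$ in the list. Proposition \ref{key} gives a current $M$ dominating $A$ and $B$ with $(M,W)\leq(A,W)$.

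Put $x:=M-A$. By \eqref{dom}, $(x,D)\geq0$ for every current $D$. Since $W-\omega-A$ is a current and $(x,W)\leq0$, it follows that $(x,\omega)=(x,A)=0$. Hence $(x,x)=(x,M)\geq0$. As $(\omega,\omega)>0$, \eqref{rad} gives $(x,\cdot)=0$. This proves (iii).

If (iii) holds, then $(M,M)=(A,M)=(A,A)$, and likewise $(M,M)=(cB,cB)$. This is (ii). If (ii) holds, two applications of \eqref{dom} give
$$(A,cB)^2\leq(M,M)^2=(A,A)(cB,cB),$$
which together with \eqref{KT} is (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{BM}]
Write $T:=T_1\wedge\dots\wedge T_{n-p}$, and rescale $B$ so that $m(A)=m(B)$. The numbers $s_i:=\int\np{A^{p-i}\wedge B^i\wedge T}$ are positive, and log-concave in $i$ by \eqref{KT}. Hence $s_i\geq s_0=s_p$. Expanding $m(A+\lambda B)$ for $\lambda>0$ gives the inequality, with equality exactly when all the $s_i$ are equal.

If $M$ dominates $A$ and $B$ and $m(M)=s_0$, then $s_i\leq s_0$ by \eqref{dom}, so all the $s_i$ are equal.

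Conversely, suppose that all the $s_i$ are equal. Apply Theorem \ref{main} with reference currents $T_1,\dots,T_{n-p}$ and $p-2$ copies of $A$. We get $M$ dominating $A$ and $B$ such that the numbers $m_i:=\int\np{A^{p-i}\wedge M^i\wedge T}$ satisfy $m_1=m_0$. The sequence $m_i$ is positive, non-decreasing by \eqref{dom}, and log-concave. It is therefore constant, and $m(M)=m(A)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{convex}]
The condition is sufficient by the monotonicity of mixed volumes. For the converse, rescale $L$ so that $V(K,K,\mathcal K)=V(K,L,\mathcal K)=V(L,L,\mathcal K)$. After translations and a common dilation, all the bodies lie in the unit simplex $\Sigma$.

On $(\mathbb C^*)^n$ put $y_i:=\log|z_i|^2$ and $\phi_K:=\max_{x\in K}x\cdot y$. This function is the local potential of a current on $\mathbb P^n$ in the hyperplane class. Let $A$, $B$ and $T_l$ be the currents associated in this way with $K$, $L$ and $K_l$. Their mixed non-pluripolar masses are $n!$ times the mixed volumes. The same holds for convex functions of $y$ at bounded distance from these potentials (see e.g. \cite{BB}).

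Choose $x_l$ and $\epsilon>0$ with $x_l+\epsilon\Sigma\subset K_l$. For $H_l$ we may then take the current with potential $x_l\cdot y+\epsilon\log(1+\sum_ie^{y_i})$. With the list $A,B,T_l,H_l$, the function $\rho$ is locally bounded on $(\mathbb C^*)^n$.

Let $u$ and $M$ be given by Proposition \ref{key}, as in the proof of Theorem \ref{main}. The function $\ell:=u-\phi_L+\phi_K$ is a difference of quasi-psh functions on $\mathbb P^n$, and it is pluriharmonic on $(\mathbb C^*)^n$. By the support theorem, $dd^c\ell$ is a real combination of the coordinate hyperplanes. Hence $\ell=a\cdot y+\mathrm{const}$ for some $a\in\mathbb R^n$.

Up to a polar current, $M$ has the potential $\phi_K+h(u)$ on $(\mathbb C^*)^n$. This is at bounded distance from $\max(\phi_K,\phi_{L+a})=\phi_{K'}$, where $K'$ is the convex hull of $K\cup(L+a)$. Therefore
$$n!\,V(K',K',\mathcal K)=(M,M)=(A,A)=(B,B),$$
which is the assertion.
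\end{proof}

\end{document}
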